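\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\let\om=\omega \let\pa=\partial \let\na=\nabla \let\ka=\kappa
\let\ls=\lesssim \let\lap=\lessapprox \let\ve=\varepsilon \let\vr=\varrho
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cL{\mathcal L}\def\cB{\mathcal B}\def\cI{\mathcal I}\def\cT{\mathcal T}
\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cK{\mathcal K}\def\cA{\mathcal A}

\begin{document}
\title{The stability threshold of the 2D Couette flow in every Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Navier--Stokes equations on $\T\times\R$ near the Couette flow, we determine the threshold exponent for vorticity perturbations in $H^s$, for every $s\ge0$. It is $\beta_s=\max\{\frac12-\frac s3,\frac13\}$. Enhanced dissipation and inviscid damping hold for perturbations of size $\nu^{\beta_s}|\ln\nu|^{-A}$, and for perturbations of size $\epsilon_0\nu^{1/2}$ in $L^2$. Enhanced dissipation fails for some perturbations of size $\nu^{\beta_s-\epsilon}$. In particular the exponent $1/3$ is already reached in $H^{1/2}$, and no finite amount of regularity lowers it.
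\end{abstract}
\maketitle

\section{Introduction}
We study the incompressible Navier--Stokes equations with small viscosity $\nu$ on $\T\times\R$, $\T=\R/2\pi\Z$, near the Couette flow. If the velocity is $U=(y,0)+V$ and the vorticity is $-1+\om$, then
\begin{equation}\label{NS}
\pa_t\om+y\pa_x\om-\nu\Delta\om=-V\cdot\na\om,\qquad V=(\pa_y,-\pa_x)(-\Delta)^{-1}\om,\qquad \om|_{t=0}=\om_{in}.
\end{equation}
We always take $V_{in}\in H^1$, so that the solution is global and unique. No estimate below depends on the size of $V_{in}$ in $L^2$. With $\|\cdot\|$ the $L^2$ norm,
\begin{equation}\label{ens}
\|\om(t)\|^2+2\nu\int_0^t\|\na\om\|^2=\|\om_{in}\|^2 .
\end{equation}
Let $f_0$ be the average of $f$ in $x$, and $f_{\neq}=f-f_0$. Solutions of the linearized equation satisfy, with $X=L^2$, the enhanced dissipation and inviscid damping estimates
\begin{equation}\label{ED}
\|\om_{\neq}(t)\|\le Ce^{-c\nu^{1/3}t}\|\om_{in}\|_X,\qquad \|V_{\neq}\|_{L^2_{t,x,y}}\le C\|\om_{in}\|_X .
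\end{equation}
Masmoudi and Zhao \cite{MZ1} posed the following form of the threshold problem.

\smallskip
\emph{For a space $X\subset L^2$, how small can $\beta$ be if \eqref{ED} is to hold for all solutions of \eqref{NS} with $\|\om_{in}\|_X\ll\nu^\beta$?}
\smallskip

The exponent $\beta=\frac12$ was obtained by Bedrossian, Vicol and Wang \cite{BVW} in $H^s$, $s>1$. In \cite{MZ1} it was obtained in $H^{log}_xL^2_y$, and in $L^2$ at the size $\nu^{1/2}|\ln\nu|^{-1}$, in both cases with $V_{in}$ equally small. Li, Masmoudi and Zhao \cite{LMZ1} showed that $\frac12$ is sharp in $H^1_xL^2_y$, by proving transient growth near a thin shear layer.

The exponent $\beta=\frac13$ is due to Masmoudi and Zhao \cite{MZ2} for large $s$, and to Wei and Zhang \cite{WZ} for $s\ge2$; see also \cite{Kn}. Smaller exponents are available in Gevrey classes \cite{BMV,LMZ2}.

We know of no exponent below $\frac12$ for $s<2$. To our knowledge the optimality of $\frac13$ has been supported only by a heuristic count of echoes, as in \cite[Section 2]{Kn}; the echo constructions of \cite{DM,DZ} concern the Euler equations. For the analogous threshold problems in plasmas, see \cite{ZZ1,ZZ2}. Our main result gives the exponent for all $s$.

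\begin{theorem}\label{main}
Let $s\ge0$ and $\beta_s=\max\{\frac12-\frac s3,\frac13\}$.

{\rm(1)} There are absolute constants $A,C,c,\nu_0>0$ such that, if $\nu\le\nu_0$ and $\|\om_{in}\|_{H^s}\le\nu^{\beta_s}|\ln\nu|^{-A}$, then \eqref{ED} holds with $X=L^2$.

{\rm(2)} For every $\epsilon>0$ there is $\gamma>0$ with the following property. For all sufficiently small $\nu$ there are a smooth datum with $\|V_{in}\|+\|\om_{in}\|_{H^s}\le\nu^{\beta_s-\epsilon}$ and a time $t\ge\nu^{-1/3-\gamma}$ at which
\[
\|\om_{\neq}(t)\|\ge\nu^{11+s},\qquad \|\pa_y\om_0(t)\|_{L^\infty}\ge c .
\]
Hence the first estimate in \eqref{ED} fails for $X=H^s$, whatever its constants.
\end{theorem}

For $s=0$ no logarithm is needed.

\begin{theorem}\label{L2}
There are $\epsilon_0,C,c>0$ such that, if $0<\nu<1$ and $\|\om_{in}\|\le\epsilon_0\nu^{1/2}$, then
\[
\|\om_{\neq}(t)\|\le Ce^{-c\nu^{1/3}t}\|(\om_{in})_{\neq}\|,\qquad \|\pa_xV\|_{L^2_{t,x,y}}\le C\|(\om_{in})_{\neq}\| .
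\]
\end{theorem}

Theorem \ref{main}(1) follows, by \eqref{emb}, from a criterion that involves no derivatives: smallness in $L^2$ is only needed on thin strips.

\begin{theorem}\label{strip}
There are $A,C,c,\nu_0>0$ such that \eqref{ED} holds with $X=L^2$ whenever $\nu\le\nu_0$ and
\[
\|\om_{in}\|_{L^2(\T\times I)}\le\nu^{1/2}|\ln\nu|^{-A}\quad\text{for every interval $I$ of length }\nu^{1/3}.
\]
\end{theorem}

H\"older's inequality and the example of Section \ref{s4} then give:

\begin{corollary}\label{Lp}
For $2\le q\le\infty$ the threshold exponent in $L^2\cap L^q$ is $\frac13+\frac1{3q}$.
\end{corollary}

We describe the main ideas. In Theorem \ref{strip}, $V^2$ is too large to be estimated in absolute value. However, it oscillates along trajectories, since vorticity at vertical distance $d$ passes by at speed $d$. We integrate by parts in time, using kernels written in diffusive Lagrangian labels (cf.\ \cite{Co}). This shows that particles stay in their strips, and that a pointwise hypocoercive inequality of the type in \cite{Vi} survives. Together these give $\|\om(t)\|_{L^\infty}\ll1/t$ up to the time $\nu^{-1/3}$.

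For the instability we use a shear layer slightly wider than $\nu^{1/3}$, which carries a neutral mode of wave number $1$. For $s\le\frac12$ the layer is an admissible datum, and this case is a variant of \cite{LMZ1}. For $s>\frac12$ the flow has to build the layer. It does so by a finite chain of echoes against a smooth wave, the mechanism of \cite{Be,DM,DZ}. We give the wave a large wave number $m$. The chain then stays weakly nonlinear, and the wave is dissipated before the mode $1$ reacts.

\begin{remark}
For $s\ge2$ the logarithm in Theorem \ref{main}(1) is unnecessary by \cite{WZ}. We have not removed it for $0<s<2$. Theorem \ref{main}(2) makes no claim about the second estimate in \eqref{ED}.
\end{remark}

\noindent\textbf{Notation.} Put $N=\nu^{-1/3}$ and $\Lambda=\ln N$. We write $f=\int\hat f(p)e^{i(kx+\xi y)}dp$, where $p=(k,\xi)$ and $dp$ includes the sum over $k\in\Z$. The velocity with vorticity $f$ is $V[f]$, and $Q(f,g)=-V[f]\cdot\na g=-\na\cdot(V[f]g)$. The operator $y\pa_x$ becomes $-k\pa_\xi$, and
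\begin{equation}\label{Q}
\widehat{Q(f,g)}(p)=-\int_{p_1+p_2=p}\frac{p_1\times p_2}{|p_1|^2}\hat f(p_1)\hat g(p_2),\qquad p_1\times p_2=k_1\xi_2-\xi_1k_2 .
\end{equation}
The zero mode satisfies
\begin{equation}\label{zero}
(\pa_t-\nu\pa_y^2)V^1_0=(V^2\om)_0,\qquad \om_0=-\pa_yV^1_0 .
\end{equation}
Mollification preserves our smallness hypotheses, so we assume $V_{in}\in H^\infty$.

\section{Enhanced dissipation and inviscid damping in $L^2$}
In this section we prove Theorem \ref{L2}. The multiplier is of the kind used in \cite{BVW,DWZ}; the logarithm is removed by the commutator estimate. For real $|k|\ge\frac12$ let
\[
M(p)=\arctan\frac\xi k+\arctan\frac{\xi\operatorname{sgn}k}{N|k|^{1/3}+|k|}.
\]
Then $|M|\le\pi$, $|\na M|\ls1/|k|$, and
\[
k\pa_\xi M+\nu|p|^2\gtrsim k^2|p|^{-2}+\nu^{1/3}|k|^{2/3}+\nu|p|^2 .
\]
Indeed, $\nu|p|^2\ge\nu^{1/3}|k|^{2/3}$ unless $|k|\le\nu^{-1/2}$ and $|\xi|\le N|k|^{1/3}$, and in that case the second arctangent supplies this term. Set
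\[
\mathcal E=\langle(4+M)\om_{\neq},\om_{\neq}\rangle\approx\|\om_{\neq}\|^2,\qquad
\mathcal D=\|\pa_xV\|^2+\nu^{1/3}\||D_x|^{1/3}\om\|^2+\nu\|\na\om_{\neq}\|^2 .
\]
Since $V$ is divergence free,
\[
\mathcal E'+c\mathcal D\le C\|V^2\pa_y\om_0\|\,\|\om_{\neq}\|+|\langle[M,V\cdot\na]\om_{\neq},\om_{\neq}\rangle| .
\]
We have $\|V^2\|_{L^2_xL^\infty_y}^2\ls\|V^2\|\|\pa_yV^2\|\le\|\pa_xV\|^2$. So the first term on the right is at most $\frac c2\mathcal D+C\|\pa_y\om_0\|^2\mathcal E$.

By \eqref{Q}, the commutator is bounded by a constant times
\[
\int_{p_3=p_1+p_2}\frac{|p_1\times p_2|}{|p_1|^2}|M(p_3)-M(p_2)|\,|\hat\om(p_1)\hat\om_{\neq}(p_2)\hat\om_{\neq}(p_3)| .
\]
By symmetry we may restrict to $|k_2|\le|k_3|$. With $D=|\xi_1|+|k_1|+|k_2|+|k_3|$,
\[
|M(p_3)-M(p_2)|\ls\min(1,|p_1|/|k_2|)\ls|p_1|/D .
\]
The kernel is therefore $\ls D^{-1}\big(\frac{|k_1|}{|p_1|}|\xi_2|+|k_2k_3|^{1/2}\big)$. Lemma \ref{tri} bounds the commutator by
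\[
C\|\om\|\big(\|\pa_xV\|\|\pa_y\om_{\neq}\|+\||D_x|^{1/2}\om\|^2\big)\le C\nu^{-1/2}\|\om\|\mathcal D,
\]
where we used $\nu^{1/2}|k|\le\nu k^2+\nu^{1/3}|k|^{2/3}$. By \eqref{ens}, $\nu^{-1/2}\|\om\|\le\epsilon_0$ and $\int_0^\infty\|\pa_y\om_0\|^2\le\epsilon_0^2$. Since $\mathcal D\gtrsim\nu^{1/3}\mathcal E$, Gronwall's lemma proves Theorem \ref{L2}. \qed

\section{Enhanced dissipation and inviscid damping under smallness on strips}
In this section we prove Theorem \ref{strip}. Let
\[
[f]=N^{1/2}\sup_{|I|=1/N}\|f\|_{L^2(\T\times I)},\qquad \theta=\Lambda^{-A},\qquad \ka=C_*\theta,
\]
so that $[\om_{in}]\le\theta/N$. We write $X\lap Y$ for $X\le C\Lambda^CY$, with $C$ independent of $A$ and $C_*$. If $A$ is large and $\nu_0$ is small, each of the finitely many quantities below that are $\lap\ka$ is as small as we wish.

For $t>0$ put
\[
T_t=\min(t,N),\qquad h_t=(\nu T_t)^{1/2},\qquad r_t=\max(1,T_t)h_t,\qquad \alpha_t=\nu^{1/2}(r_th_t)^{-1/2}.
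\]
Thus $\alpha_t=t^{-1/2}$ for $t\le1$ and $\alpha_t=1/T_t$ for $t\ge1$. The bootstrap assumption is that, on $(0,t^*]$,
\begin{equation}\label{boot}
\|\om\|_\infty+h_t\|\pa_y\om\|_\infty+r_t\|\pa_x\om\|_\infty\le\ka\alpha_t,\qquad [\om]\le\ka/N .
\end{equation}
It holds for small $t^*$ if $C_*\ge2$.

\begin{proposition}\label{pboot}
For a suitable absolute constant $C_*$, \eqref{boot} implies the same bounds with $\ka/2$ in place of $\ka$. Hence \eqref{boot} holds for all $t>0$.
\end{proposition}

By \eqref{log}, $\|\na V\|_\infty\ls\ka\alpha_t\ln(e/h_t)$. A \emph{block} is an interval $J=[t_0,t_1]\subset(0,t^*]$ whose length $T$ satisfies $1\le T\le C_0T_{t_0}$. Here $C_0\ge1$ is an absolute constant fixed later. On a block, with $h=(\nu T)^{1/2}$,
\begin{equation}\label{H}
T\|\om\|_\infty+Th\|\na\om\|_\infty+T^2h\|\pa_x\om\|_\infty+T\|\na V\|_\infty+N[\om]\lap\ka .
\end{equation}
We use the forward and backward operators
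\[
\cL=\pa_t+U\cdot\na-\nu\Delta,\qquad \cB=\pa_t+U\cdot\na+\nu\Delta .
\]
On each block, $P$ denotes the solution of
\begin{equation}\label{P}
\cB P-P/T=V^2,\qquad P(t_1)=0 .
\end{equation}
We need three lemmas. Each holds on any block.

\begin{lemma}\label{la}
There is a function $a$ with $T|a|+Th|\na a|+T^2|\cL a-\pa_xV^2|\lap\ka$. Moreover $|\na P|\lap\ka$.
\end{lemma}

\begin{lemma}\label{lgrad}
If $\cL f=0$ and $q\in\{2,\infty\}$, then
$h\|\pa_yf(t_1)\|_{L^q}+Th\|\pa_xf(t_1)\|_{L^q}\le C_1\|f(t_0)\|_{L^q}$, with $C_1$ independent of $C_0$.
\end{lemma}

\begin{lemma}\label{lP}
We have $\|P\|_\infty\lap\ka/N$. If $T=C_0N$, then also
\[
\mathcal P:=\sup_J\|P\|+\nu^{1/2}\|\na P\|_{L^2(J;L^2)}\lap W:=\sup_J\|\om_{\neq}\| .
\]
\end{lemma}

In their proofs $z=(x,y)$, a prime means evaluation at $z'$, and $\delta f=f-f'$. Let $\cL_2$ and $\cB_2$ be the operators $\pa_t+U\cdot\na_z+U'\cdot\na_{z'}\mp\nu(\Delta_z+\Delta_{z'})$. Integration by parts gives
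\begin{equation}\label{two}
\begin{split}
\cL\int\Psi\om'dz'&=\int(\cL_2\Psi)\om'dz'-2\nu\int\na_{z'}\Psi\cdot(\na\om)'dz',\\
\cB\int\Psi\om'dz'&=\int(\cB_2\Psi)\om'dz' .
\end{split}
\end{equation}
We have $V^2=K*\om$ with $K=-\pa_x\Gamma$, where $\Gamma$ is the Green function \eqref{Gam}.

\begin{proof}[Proof of Lemma \ref{la}]
For $\tau=T$, and for the powers of two $\tau\in[1,T]$, let $P_\tau$ solve $\cL P_\tau+P_\tau/\tau=V^2$ with $P_\tau(t_0)=0$. We argue by continuity, assuming on an initial part of $J$ that
\begin{equation}\label{lab}
|\pa_xP_\tau|+\tau^{-1}|\pa_yP_\tau|\le\frac1{10T}\quad\text{for all these }\tau .
\end{equation}

\emph{Step 1: construction of $a$.} Regard all functions as periodic on $\R^2$. Multiply $K$ by a cutoff in $x$, supported in $|x|\le3\pi/2$, whose $2\pi\Z$-translates sum to one. A dyadic partition of unity then gives $K=K_0+\sum K_{r,d}$, where $r\ge d$ range over $\{2^jh\}_{j\ge0}$ and:
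\begin{itemize}
\item $K_0$ is supported in $|y|\le2h$, and $\|K_0\|_{L^1}\lap h$;
\item $K_{r,d}$ is supported in $|x|\le2r$, $d/2\le|y|\le2d$, and vanishes unless $r=d$ or $r\ls1$;
\item $|\pa_x^i\pa_y^jK_{r,d}|\ls c_dr^{-1-i}d^{-j}$, with $c_d=(1+d)^{-1}$.
\end{itemize}
The sum of $c_d$ over the pairs that occur is $\lap1$. By \eqref{H}, $|K_0*\pa_x\om|\lap\ka/T^2$. If $r/d>T$, then $|\pa_xK_{r,d}*\om|\ls c_d(d/r)\|\om\|_\infty\lap c_d\ka/T^2$.

If $\tau=r/d\le T$, put
\[
m=K_{r,d}/y,\qquad \Psi=m(\delta x,\delta y-\delta P_\tau),\qquad a_{r,d}=\int\Psi\om'dz' .
\]
Then $y\pa_xm=\pa_xK_{r,d}$ and $|\pa_x^i\pa_y^jm|\ls c_dr^{-1-i}d^{-1-j}$. Suppose that $(\delta x,\delta y-\sigma\delta P_\tau)\in\operatorname{supp}m$ for some $\sigma\in[0,1]$. Then \eqref{lab} gives $|\delta y|\le3d$ and $|\delta P_\tau|\ls r/T$, and \eqref{H} gives $|\delta V^1|\ls r/T$. Since $\cL(y-P_\tau)=P_\tau/\tau$,
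\[
\cL_2\Psi=(\delta y+\delta V^1)\pa_1m+\tau^{-1}\delta P_\tau\,\pa_2m+O(\nu|\na^2m|),
\]
with $m$ evaluated at $(\delta x,\delta y-\delta P_\tau)$. Removing the shift from the term $\delta y\,\pa_1m$ costs $d\cdot\frac rT\cdot c_dr^{-2}d^{-2}=c_d/(Trd)$. The other three terms obey the same bound, since $\tau d=r$ and $\nu d^{-2}\le1/T$. Thus
\[
\cL_2\Psi=\pa_xK_{r,d}(\delta z)+O\big(c_d/(Trd)\big),
\]
and the error is supported in a box of area $O(rd)$. The last term of the first identity in \eqref{two} is $\ls\nu c_dh^{-1}\|\na\om\|_\infty\lap c_d\ka/T^2$. Finally $|a_{r,d}|+h|\na a_{r,d}|\ls c_d\|\om\|_\infty$. So $a=\sum a_{r,d}$ has the stated properties.

\emph{Step 2: improvement of \eqref{lab}.} Let $\ka_1\lap\ka$ bound the left side of the estimate for $a$, and also $T|\na V|$. Put $\cL_\tau=\cL+1/\tau$ and
\[
v=\pa_xP_\tau,\qquad w=\pa_yP_\tau,\qquad q=v-a(1-w).
\]
Differentiating the equation of $P_\tau$ gives
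\begin{align*}
\cL_\tau w&=\pa_yV^2(1-w)-(1+\pa_yV^1)v=-q+O(\ka_1/T),\\
\cL_\tau q&=(\pa_xV^2-\cL a)(1-w)-\pa_xV^1v-a/\tau+a\cL_\tau w-2\nu\na a\cdot\na w .
\end{align*}
Hence $|\cL_\tau q|\le C\ka_1/(T\tau)+2\ka_1\nu^{1/2}T^{-3/2}|\na w|$. Let $\Phi=q^2+\tau^{-2}w^2$. The term with $\na w$ is absorbed by the dissipation $2\nu\tau^{-2}|\na w|^2$, at the cost $2\ka_1^2\tau^2T^{-3}q^2\le2\ka_1^2\Phi/\tau$. Therefore
\[
\cL\Phi\le-\frac{2\Phi}\tau+\frac{2|q||w|}{\tau^2}+\frac{C\ka_1}{T\tau}\Phi^{1/2}+\frac{2\ka_1^2}\tau\Phi\le-\frac\Phi{2\tau}+\frac{C\ka_1^2}{T^2\tau}.
\]
Since $\Phi(t_0)=a^2$, the maximum principle gives $\Phi\ls\ka_1^2/T^2$. This improves \eqref{lab}, which therefore holds on $J$. In particular $|\na P_T|\lap\ka$.

\emph{Step 3: the backward equation.} Apply the reflection $(t,x,V^2)\mapsto(-t,-x,-V^2)$. It preserves the Biot--Savart law and \eqref{H}, exchanges $\cB$ with $-\cL$, and turns $P$ into $P_T$. Steps 1 and 2 apply to the reflected system. The only change is that the second identity in \eqref{two} replaces the first, so that one error term is absent.
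\end{proof}

\begin{proof}[Proof of Lemma \ref{lgrad}]
Let $u=T(\pa_xf+a\pa_yf)$ and $w=\pa_yf$. In $\cL u$ the coefficient $\pa_xV^2$ of $w$ cancels against $\cL a$. With $\ka_1$ as above,
\[
T\cL w=-u+O(\ka_1)(|u|+|w|),\qquad T\cL u=O(\ka_1)(|u|+|w|+h|\na w|).
\]
Let $\sigma=(t-t_0)/T$ and $\Phi=4f^2+h^2(5\sigma w^2+4\sigma^2uw+\sigma^3u^2)$. A direct computation gives
\begin{align*}
Th^{-2}\cL\Phi\le{}&-2w^2-(w+\sigma u)^2-2\sigma h^2\big(|\na w|^2+|2\na w+\sigma\na u|^2\big)\\
&+C\ka_1\big(w^2+\sigma^2u^2+\sigma h^2|\na w|^2\big)\le0 .
\end{align*}
So both $\sup\Phi$ and $\int\Phi$ are nonincreasing. At $t_0$ we have $\Phi=4f^2$, and at $t_1$ we have $\Phi\gtrsim h^2(u^2+w^2)$.
\end{proof}

For Lemma \ref{lP} and for the inviscid damping we use a second family of kernels. Let $\chi=\chi_0(Ny)$, where $\chi_0$ is smooth, even and monotone on $\R_+$, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. For $\mathsf K=-\Gamma$ or $\mathsf K=\pa_x^{-1}\Gamma$ set
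\begin{equation}\label{m}
m=\chi\mathsf K/y,\qquad \Psi=m(\delta x,\delta y-\delta P),\qquad \phi=\int_{\T\times\R}\Psi\om'dz' .
\end{equation}
Let $H(z)=|y|^{-1}e^{-|y|/4}1_{|y|\ge1/(2N)}$, and let $|z|$ be the distance to the origin in $\T\times\R$. Then
\[
\int(1+|z|^{-1})H\lap1,\qquad H*|f|\lap[f].
\]
By \eqref{Gam}, for $|\sigma|\le1/(2N)$ and $i+j\le3$,
\[
|\pa_x^i\pa_y^jm(x,y+\sigma)|\lap|z|^{-i}|y|^{-j}H(z).
\]
Suppose $\|P\|_\infty\le1/(4N)$. We apply the chain rule, using $\cB(y-P)=-P/T$ and $|\na P|\le1$, and compare each term with its value at $P=0$. Since $\nu N^3=1\ls N/T$ and $|\delta V^1|\lap\ka|\delta z|/T$, we get
\begin{equation}\label{B2}
\begin{gathered}
\cB_2\Psi=(\chi\pa_x\mathsf K+2\nu\Delta m)(\delta z)+\pa_xm(\delta z)\,\delta V^1+E,\\
|\pa_xm\,\delta V^1|\lap\frac\ka TH(\delta z),\qquad
|E|\lap H(\delta z)\Big\{\Big(\frac1{|\delta z|}+\frac NT\Big)|\delta P|+\frac{|\na P|+|\na P|'}N\Big\}.
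\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{lP}]
Take $\mathsf K=-\Gamma$. By \eqref{two} and \eqref{B2}, $V^2=\cB\phi+R$ with
\[
R=\big((1-\chi)K-2\nu\Delta m\big)*\om-\int(\pa_xm\,\delta V^1+E)\,\om'dz' .
\]
Hence
\begin{equation}\label{Pphi}
(\cB-1/T)(P-\phi)=R+\phi/T .
\end{equation}
The convolution kernel in $R$ has $L^1$ norm $\lap1/N$. As long as $\|P\|_\infty\le1/(4N)$, \eqref{H} and \eqref{B2} give
\[
|\phi|\lap[\om]\lap\ka/N,\qquad |R|\lap\|\om\|_\infty/N+[\om]/T\lap\ka/(NT).
\]
The maximum principle for \eqref{Pphi} gives $|P|\lap\ka/N$. By continuity, backward from $t_1$, this holds on all of $J$.

Now let $T=C_0N$, so that $\|\om\|_\infty\lap\ka/N$. The kernels $m$ and $K$ have zero mean in $x$, so the convolution terms involve only $\om_{\neq}$. The contribution of $\om_0$ to $\int\pa_xm\,\delta V^1\om'dz'$ is $-\pa_xm*(V^1_{\neq}\om_0)$. In the terms containing $P$ we put $\om$ in $L^\infty$ and $P$ in $L^2$. Young's inequality yields
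\[
\|\phi\|+N^{-1}\|\na\phi\|+N\|R\|\lap W+\ka\|P\|+\ka N^{-1}\|\na P\| .
\]
For $\|\phi\|$ alone the last term is absent. The energy estimate for \eqref{Pphi} now gives $\mathcal P\lap W+\ka\mathcal P$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pboot}]
\emph{The strip norm.} Let $t\le N$, $\vartheta(\sigma)=e^{-\sqrt{1+\sigma^2}}$ and
\[
I_{y_0}(t)=N\int\vartheta(N(y-y_0))\,\om^2 .
\]
Then $\sup_{y_0}I_{y_0}\approx[\om]^2$. On a block take $\Theta=\vartheta(N(y-P-y_0))$. We have
\[
\frac d{dt}\int\Theta\om^2\le\int(\cB\Theta)\om^2,\qquad \cB\Theta\le C(N|P|/T+1/N)\Theta .
\]
So across the block $I_{y_0}$ grows by a factor of at most $\exp(CN\|P\|_\infty+CT/N)$. On $[0,2]$ we use the weight with $P=0$, together with
\[
\int_0^2N\|V^2\|_\infty\lap\int_0^2\big(N[\om]+\|\om\|_\infty\big)\lap\ka .
\]
The rest of $[0,t]$ is covered by $O(\Lambda)$ dyadic blocks of total length at most $N$. By Lemma \ref{lP}, $[\om(t)]\ls\theta/N$.

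\emph{The gradient.} For all $t\le t^*$ we claim that
\begin{equation}\label{gr}
h_t\|\pa_y\om(t)\|_\infty+r_t\|\pa_x\om(t)\|_\infty\ls\|\om(t-T_t/2)\|_\infty .
\end{equation}
For $t\ge2$ this is Lemma \ref{lgrad}. For $t\le2$ we have $t\|\na U\|_\infty\le4$ on $[t/2,t]$. So $4\om^2+\nu(t'-t/2)|\na\om|^2$ is a subsolution for $t'\in[t/2,t]$, and \eqref{gr} follows.

\emph{The supremum.} Let $S$ be the supremum of $\|\om(t)\|_\infty/\alpha_t$ over $t\le\min(t^*,N)$. Average $\om(t)$ over a box with sides $\eta r_t\le1$ and $\eta h_t\le1/N$. The two bounds just proved give
\[
\|\om(t)\|_\infty\ls\eta S\alpha_t+\eta^{-1}(r_th_tN)^{-1/2}[\om(t)]\ls(\eta S+\eta^{-1}\theta)\alpha_t .
\]
Choosing $\eta$ small gives $S\ls\theta$. For $t\ge N$, the maximum principle gives $[\om]\ls\|\om\|_\infty\ls\theta/N$. With \eqref{gr}, we have obtained \eqref{boot} with $C\theta$ in place of $\ka$, where $C$ is absolute. Take $C_*=2C$.
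\end{proof}

\begin{proof}[Proof of Theorem \ref{strip}]
\emph{Enhanced dissipation.} Fix $C_0$ with $C_1C_0^{-3/2}\le\frac14$, and consider a block with $t_0\ge N$ and $T=C_0N$. Write $\om=f+g$, where $\cL f=\cL g=0$, $f(t_0)=\om_{\neq}(t_0)$ and $g(t_0)=\om_0(t_0)$. Then $\|f\|\le\|\om_{\neq}(t_0)\|$ on $J$, and by Lemma \ref{lgrad}
\[
\|f_{\neq}(t_1)\|\le\|\pa_xf(t_1)\|\le\tfrac14\|\om_{\neq}(t_0)\| .
\]
Let $\bar g=e^{\nu(t-t_0)\pa_y^2}\om_0(t_0)$. By \eqref{boot}, $|\bar g_y|\le\ka$ and $\nu^{1/2}|\bar g_{yy}|\ls\ka(t-t_0)^{-1/2}$. Since $\cL(g-\bar g)=-V^2\bar g_y$, we have $\|g-\bar g\|\le\ka W$ for $t\le t_0+1$.

For later times we compare $g$ with $G=\bar g(t,y-P)$. It satisfies $\|G-\bar g\|\le\ka\|P\|$ and
\[
\cL G=\nu\bar g_{yy}|\na P|^2-\bar g_yP/T+2\nu\na\cdot(\bar g_y\na P),
\]
where the derivatives of $\bar g$ are evaluated at $y-P$. We have $|\na P|\le1$ and $\int_{t_0+1}^{t_1}\nu\|\bar g_{yy}\|_\infty^2\lap\ka^2$. So the energy estimate gives $\|g-G\|\lap\ka(W+\mathcal P)$. By Lemma \ref{lP}, $\|g_{\neq}\|\le\|g-\bar g\|\le W/8$ on $J$.

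It follows that $W\le\frac87\|\om_{\neq}(t_0)\|$ and $\|\om_{\neq}(t_1)\|\le\frac12\|\om_{\neq}(t_0)\|$. Iteration, with \eqref{ens} on $[0,N]$, proves the first estimate in \eqref{ED}.

\emph{Inviscid damping.} Take $\mathsf K=\pa_x^{-1}\Gamma$ in \eqref{m}. The symbol of $m$ is a constant multiple of
\[
\frac1{k|k|}\int_0^\infty\chi e^{-|k|y}\,\frac{\sin\xi y}y\,dy .
\]
It is uniformly bounded, because $\chi e^{-|k|y}$ has variation at most $2$. The symbol of $(1-\chi)\Gamma$ is $O(1/N)$. Moreover $\|V_{\neq}\|^2=\langle\Gamma*\om,\om\rangle$ and $\frac d{dt}\langle\phi,\om\rangle=\langle\cB\phi,\om\rangle$.

By Lemmas \ref{la} and \ref{lP}, the last two terms of $\cB_2\Psi$ in \eqref{B2} define operators of $L^2$ norm $\lap\ka/T$. Also $\|\phi-m*\om\|\lap\ka\|\om\|$. So on each block
\[
\int_J\|V_{\neq}\|^2\le\langle m*\om,\om\rangle\Big|_{t_0}^{t_1}+C\int_J\big(N^{-1}\|\om_{\neq}\|^2+\nu\|\na\om\|^2\big)+C\Lambda^C\ka\|\om_{in}\|^2 .
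\]
Sum over $O(\Lambda)$ blocks covering $[1,C_2N\Lambda]$. The boundary terms telescope, and the integrals are $\ls\|\om_{in}\|^2$ by enhanced dissipation and \eqref{ens}. Outside this interval use $\|V_{\neq}\|\le\|\om_{\neq}\|$ and enhanced dissipation, with $C_2$ large.
\end{proof}

\section{Failure of enhanced dissipation near a shear layer}\label{s4}
The letters of the previous section are now reassigned. Fix $0<\delta\le10^{-4}$, let $\nu$ be small, and put
\[
L=N^\delta,\qquad h=L/N,\qquad T=NL^{1/4},
\]
so that $hT=L^{5/4}$ and $\nu Th^{-2}=L^{-7/4}$. We use the Wiener algebra norm $\|f\|_W=\int|\hat f|\,dp$.

Let $\varphi\ge0$ be smooth, even, supported in $1\le|\xi|\le2$, and such that $\pi\int_0^\infty\xi\varphi\,d\xi=1$. The function $\Xi(\xi)=\pi\int_\xi^\infty\sigma\varphi(\sigma)d\sigma$ is even, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. Define the layer $\om^*$ and the mode $g^*$ by
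\[
\hat\om^*(0,\xi)=-h^2\varphi(h\xi),\qquad \hat g^*(\pm1,\xi)=h\,\Xi(h\xi),
\]
all other coefficients being zero.

\begin{proposition}\label{late}
Let $0<b\le\nu^{10}$. Suppose that at some time $t_1$
\begin{equation}\label{near}
\|\pa_y(\om_0-\om^*)\|_W\le L^{-2},\qquad \|V_0^1\|_W\le N^{-7/4},\qquad \|\om_{\neq}-bg^*\|_W\le b/L .
\end{equation}
Then at the time $t_1+T$ we have $\|\om_{\neq}\|\gtrsim bh^{1/2}$ and $\|\pa_y\om_0\|_\infty\gtrsim1$.
\end{proposition}

Under the linear Couette flow $S(t)$, the frequency $(k,\xi)$ at time $t'$ moves to $p(t)=(k,\xi-k(t-t'))$. Its amplitude is multiplied by
\begin{equation}\label{D}
\mathsf D=\exp\Big(-\nu\int_{t'}^t|p|^2\Big)\le\exp\Big(-\nu k^2(t-t')-\frac{\nu k^2(t-t')^3}{12}\Big).
\end{equation}

\begin{proof}
Take $t_1=0$. Let $\cA g=-V^2[g]\pa_y\om^*$ and $\Sigma(\xi)=h^2\xi\varphi(h\xi)$. Then
\[
\widehat{\cA g}(k,\xi)=\int\frac{k\,\hat g(k,\zeta)}{k^2+\zeta^2}\Sigma(\xi-\zeta)\,d\zeta,\qquad \int_0^\infty\Sigma=\frac1\pi .
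\]
Since $-\pa_\xi\hat g^*(1,\xi)=\pi h\Sigma(\xi)$, the mode $g^*$ is almost stationary:
\[
\|(\cA-y\pa_x)g^*\|_W\ls h\int\frac{\min(1,h|\zeta|)}{1+\zeta^2}\,d\zeta\ls h^2\Lambda .
\]
Let $e=\om_{\neq}-bg^*$ and
\[
Z(e)=\sup\|e\|_W+\int\big(\nu\|\Delta e\|_W+\nu^{1/2}\|\pa_xe\|_W+\|V^2[e]\|_W\big)dt .
\]
Assume that $Z(e)\le bhT$ on an initial part of $[0,T]$. Then $Z(\om_{\neq})\ls bhT$. The terms $\pa_y^j(V^2\om_{\neq})$, $j=0,2$, and $V_{\neq}\cdot\na\om_{\neq}$ are therefore $\ls\nu^{-1}(bhT)^2\le\nu^5b$ in $L^1_tW$. By \eqref{zero},
\begin{equation}\label{z4}
\|\pa_y(\om_0-\om^*)\|_W\ls L^{-7/4},\qquad \|V_0^1\|_W\ls N^{-7/4}.
\end{equation}
We have $(\pa_t+y\pa_x-\nu\Delta)e=\cA e+F$, where
\[
F=b(\cA-y\pa_x+\nu\Delta)g^*-V^2\pa_y(\om_0-\om^*)-V_0^1\pa_x\om_{\neq}-(V_{\neq}\cdot\na\om_{\neq})_{\neq}.
\]
Thus
\[
\int\|F\|_W\ls bT(h^2\Lambda+\nu h^{-2})+(L^{-7/4}+N^{-1/4})bhT+\nu^5b\ls bL^{-1/2}.
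\]
By \eqref{D}, the integral in $t$ of $(\nu|p|^2+\nu^{1/2}|k|+|k||p|^{-2})\mathsf D$ is bounded. Since $\|\cA e\|_W\le\|V^2[e]\|_W$, Duhamel's formula gives
\begin{equation}\label{Z4}
Z(e)\ls bL^{-1/2}+\int\|V^2[e]\|_W .
\end{equation}

To estimate the last integral, let $\vartheta$ be smooth and increase from $0$ at $\frac14$ to $1$ at $\frac12$. For $k\ge1$ put
\[
w(k,\xi)=\Big(\frac12+\frac1\pi\arctan\frac\xi k\Big)\Big(1-\frac{1_{k=1}}{hT}\vartheta(h\xi)\Big),\qquad I=\int_{k\ge1}w|\hat e|\,dp .
\]
Then $I'\le\int_{k\ge1}\big(-k\pa_\xi w+k|p|^{-2}\,w*|\Sigma|\big)|\hat e|+\|F\|_W$. Using the support of $\Sigma$, we find
\[
k\pa_\xi w\ge\frac{k^2}{\pi|p|^2}-Ch^2-\frac{Cw}T,\qquad
w*|\Sigma|\le\frac1\pi\Big(1-\frac{1_{k=1}}{hT}\Big)+Chk+C1_{|\xi|\ge1/(2h)} .
\]
Since $h^2T\ll1$, it follows that
\[
I'+\frac c{hT}\|V^2[e]\|_W\le\frac CTI+Ch^2\|\pa_xe\|_W+\|F\|_W .
\]
Consequently
\[
\sup I+\frac1{hT}\int\|V^2[e]\|_W\ls bL^{-1/2}+h^2\nu^{-1/2}Z(e)\ls bL^{-1/2}.
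\]
With \eqref{Z4} this gives $Z(e)\ls bhTL^{-1/2}$, so the assumption persists up to $T$.

At that time $\int_0^{1/h}|\hat\om(1,\xi)|d\xi\ge b-4I\ge b/2$, and Cauchy--Schwarz gives the first claim. The second follows from \eqref{z4}, because $\|\pa_y\om^*\|_\infty$ is a positive constant.
\end{proof}

\section{Formation of the layer from smooth data}
Fix $s\ge0$, and let $n=\lceil s/\delta\rceil+1$ and $b=\nu^{10+s}$. Implicit constants may now depend on $s$ and $\delta$. Put
\[
m=\lceil L^{60}\rceil,\quad \vr=m^{-1/3},\quad \mu=m^3,\quad \ve=Lmh,\quad T_0=\frac1{mh},\quad T_1=LN\vr^2 .
\]
We shall use the relations
\[
\vr\approx L^{-20},\quad \mu\le N^{1/50},\quad hT_1=L^2\vr^2,\quad T_1/T_0=L^2/\vr,\quad \nu m^2(T_1/L)^3=1 .
\]
For $0\le j\le n$ define
\[
c_j(\eta)=(j!)^2\Big(\frac{-m}{\pi\ve\eta}\Big)^j\hat\om^*(0,\eta)1_{\eta>0}.
\]
Then $|c_j|+h^{-1}|c_j'|\ls L^{-j}h^2$. The datum is $\om_{in}=\om^p_{in}+\om^c_{in}+bg^\sharp$, where
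\[
\hat\om^p_{in}(\pm m,\xi)=\tfrac\ve21_{|\xi\pm\mu|\le1},\qquad \hat\om^c_{in}(\pm nm,\pm\xi)=c_n(\xi),\qquad \hat g^\sharp=\hat g^*1_{|\xi|\ge2T_1},
\]
and the other coefficients of $\om^p_{in}$ and $\om^c_{in}$ vanish. These are the wave, the seed of the chain, and the mode that will survive. By the choice of $n$ and $b$,
\begin{equation}\label{size}
\|V_{in}\|+\|\om_{in}\|_{H^s}\ls\ve\mu^s+L^{-n}h^{3/2-s}+bh^{1/2-s}\ls\nu^{1/3}L^{62+180s}.
\end{equation}

\begin{proposition}\label{early}
The solution with this datum satisfies \eqref{near} at the time $T_1$.
\end{proposition}

The proof uses analytic norms and a Volterra estimate, as in the theory of Landau damping \cite{MV,GNR}. The radii of analyticity decrease with the solution, a device due to Chemin \cite{Ch}. Let
\[
\cM=h/\vr,\qquad \cK=L^3h/m,\qquad B_*=\cM/b .
\]
Put $B(t,0)=1$, $B(t,k)=B_*$ for $k\notin m\Z$, and $B(t,k)=\min(e^{Lt/T_1},B_*^2)$ for $k\in m\Z\setminus\{0\}$. Then $B$ is submultiplicative in $k$, and \eqref{D} gives $B(t,k)\mathsf D\le CB(t',k)$. Define the algebra norm
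\[
\|f\|_t=\int B(t,k)e^{\lambda(t)|\eta|+\sigma(t)|k|}|\hat f|\,dp,\qquad \eta=\xi+kt,
\]
where
\begin{gather*}
\lambda=h\Big(1+(1+t/T_0)^{-1/2}-\frac\Theta2\Big),\qquad \sigma=\frac{\ln(C_3L)+1-\Theta}m,\\
\Theta(t)=\int_0^t\big(\cK^{-1}\|V^2\|_{t'}+N^{1/2}\|V^1\|_{t'}\big)dt' .
\end{gather*}
Here $C_3$ is a large absolute constant. We work on an interval $[0,t^*]\subset[0,T_1]$ on which $\Theta\le1$. There $h/2\le\lambda\le2h$ and $C_3L\le e^{\sigma m}\le3C_3L$.

To make the argument rigorous, first restrict the nonlinear term to the frequencies $|k|+|\eta|\le n_1$, with $n_1$ large. All norms are then finite, and $\Theta$ solves an ordinary differential equation. The restriction does not affect the estimates below, which are uniform in $n_1$. They pass to the limit, since these Galerkin approximations converge to the solution.

Let $\Pi$ be the Fourier projection onto $\{k\ne0,\ |\xi|\le\mu/3\}$, and put
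\[
\om^p=S(t)\om^p_{in},\qquad \cG F=\int_0^tS(t-t')F\,dt',\qquad \cT u=\cG Q(\Pi u,\om^p).
\]
Then $\Pi\om^p=0$ and $\|\om^p\|_t\ls L\ve$. Since $|\hat V^1[\Pi u]|\le\mu|\hat V^2[\Pi u]|$ and $\mu\le T_0$,
\begin{equation}\label{pump}
\|\na\om^p\|_t\ls L\ve mT_1,\qquad \|Q(\Pi u,\om^p)\|_t\ls L\ve m(t+T_0)\|V^2[\Pi u]\|_t .
\end{equation}
With all time integrals taken over $[0,t^*]$, define
\begin{align*}
\cI(u)&=\int\frac{T_1}{t+T_0}\|V^2[u]\|_t\ \ge\ \frac12\int\|V^2[u]\|_t,\\
Z(u)&=\sup\|u\|_t+\int\Big(|\dot\lambda|\,\|(\pa_y+t\pa_x)u\|_t+|\dot\sigma|\,\|\pa_xu\|_t\\
&\hspace{8em}+\Lambda^{-1}\|V^1_{\neq}[u]\|_t+\mu\|V^2[(1-\Pi)u]\|_t\Big).
\end{align*}

\begin{lemma}\label{lin}
{\rm(a)} If $u=S(t)u_{in}+\cG F$, then $Z(u)\ls\|u_{in}\|_0+\int\|F\|_t$. If only modes $k\in m\Z$ occur, the right side also controls $m\int\|V^2[u]\|_t$.

{\rm(b)} $\cI(\cG\,\na\cdot\mathbf F)\ls T_1\int\|\mathbf F^2\|_t+\frac{T_1}{T_0}\int\|\mathbf F^1\|_t$.

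{\rm(c)} $\cI(\cT u)\le\frac12\cI(u)$.
\end{lemma}

\begin{lemma}\label{chain}
There is a function $u^c$, with modes in $m\Z$, such that $u^c=S(t)\om^c_{in}+\cT u^c$ and
\[
Z(u^c)+m\int\|V^2[u^c]\|_t\ls L^2h,\qquad \|\pa_y(u^c_0(T_1)-\om^*)\|_W\ls\vr .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lin}]
It suffices to follow a single frequency $(k,\xi)$ created at time $t'$. Along its path $\eta$ is constant. The product of the weight and $\mathsf D$ is at most $C$ times the initial weight, multiplied by
\[
\exp\big(-(\lambda(t')-\lambda(t))|\eta|-(\sigma(t')-\sigma(t))|k|\big).
\]
This controls the first three terms of $Z$. For $k\ne0$ let $\mathsf k(t)=|k|/|p(t)|^2$, and let $\xi(t)$ be the second component of $p(t)$. The rest of (a) follows from
\[
\int\mathsf k\,dt\le\frac\pi{|k|},\qquad \int_{|\xi(t)|>\mu/3}\mathsf k\,dt\le\frac6\mu,\qquad \int_{t'}^{T_1}\frac{|\xi(t)|}{|p(t)|^2}\,dt\ls\Lambda .
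\]

Call a time $t>t'$ \emph{resonant} if $k\xi>0$ and $|\xi|\le2|k|(t-t')$. The integral of $\mathsf k$ over the nonresonant times is at most $2/|\xi|$. At resonant times $|\xi|/(t+T_0)\le2|k|$. Hence $|\xi|\int\mathsf k\,(t+T_0)^{-1}dt\ls1$. Together with $|k|\int\mathsf k\le\pi$, this proves (b).

For (c), let a mode $p_1$ of $\Pi u$ interact at time $t'$ with a mode $p_2$ of $\om^p$. By symmetry take $k_2=-m$. The output $p=p_1+p_2$ has $k=k_1-m$ and $\xi\ge mt'+\mu/2$, and only $k\neq0$ matters. We have $|p_1\times p_2|=|p_1\times p|\le|k_1|(\xi+2\mu m)$. Also $|\eta-\eta_1|\le\mu+1\le1/h$. So the ratio of the output's contribution to $\cI(\cT u)$ to the input's contribution to $\cI(u)$ is at most an absolute constant times
\[
\ve(\xi+2\mu m)\,e^{\sigma(t')(|k|-|k_1|)}\int_{t'}^{t^*}\mathsf k\,\frac{t'+T_0}{t+T_0}\,e^{-(\lambda(t')-\lambda(t))|\eta|}\,dt .
\]
The term $2\mu m$ and the nonresonant times contribute $\ls\ve\mu mL\ll1$.

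At resonant times $k>0$, so $e^{\sigma(|k|-|k_1|)}=e^{-\sigma m}\le1/(C_3L)$. Let $\tau=t'/T_0$. Since $\eta\ge\max(\xi,kt')$, for $\tau\ge1$ we have
\[
(\lambda(t')-\lambda(t))\eta\ge ch\tau^{-1/2}\min\Big(1,\frac\xi{2kt'}\Big)\eta\ge\frac c2h\tau^{-1/2}\xi\ge\frac c2\tau^{1/2}.
\]
Using $\xi/(t+T_0)\le2k$ and $\ve T_0=L$, we see that the resonant times contribute at most
\[
\frac{C\ve T_0}{C_3L}\sup_{\tau\ge0}(1+\tau)e^{-c\sqrt\tau/2}\le\frac{C}{C_3}.
\]
This is less than $\frac14$ if $C_3$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
Let $u_n=S(t)\om^c_{in}$. For $j=n,\dots,1$ write $\cT u_j=u_{j-1}+\tilde u_j$, where the two terms have $|k|=(j-1)m$ and $|k|=(j+1)m$ respectively. The frequencies of $\tilde u_j$ satisfy $k\xi<0$ and $|\xi|\ge\mu/2$, so $\Pi\tilde u_j=0$. Also $\Pi u_0=0$. Hence $u^c=\sum u_j+\sum\tilde u_j$ solves the equation, and its zero mode is $u_0$.

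Put $f_j(t,\eta)=\hat u_j(t,jm,\eta-jmt)$, restricted to $\eta>0$ when $j=0$. By \eqref{Q},
\[
f_{j-1}(t,\eta)=-\frac\ve2\int_{|\eta_2-\mu|\le1}\int_{\substack{0\le t'\le t\\|\eta_1-jmt'|\le\mu/3}}\frac{m(\eta_1+j\eta_2)}{(jm)^2+(\eta_1-jmt')^2}\,f_j(t',\eta_1)\,\mathsf D_1\,dt'\,d\eta_2 .
\]
Here $\eta_1=\eta-\eta_2$, and $\mathsf D_1\le1$ is the product of the viscous factors of the wave and of the output. By descending induction, $f_j$ is supported in $1/(2h)\le\eta\le3/h$ and $|f_j|\ls L^{-j}h^2$. We claim that
\[
|f_j(t,\eta)-c_j(\eta)|\ls\vr L^{-j}h^2
\]
when $j\ge1$ and $|\eta-jmt|\le\mu/3$, and when $j=0$ and $t=T_1$.

At these times the viscous factors are $1+O(\nu h^{-2}T_1)=1+O(\vr)$. This proves the claim for $j=n$. In the inductive step the window $t'=\eta/(jm)+O(\mu/m)$ has closed before the time $t$ under consideration. The integral of the Lorentzian over this window is $\pi(jm)^{-2}(1+O(m/\mu))$. Replacing $\eta_1$ and $\eta_1+j\eta_2$ by $\eta$ produces an error $O(h\mu L^{1-j}h^2)$. The main term is $-\pi\ve\eta\,c_j/(j^2m)=c_{j-1}$, and the claim follows. The case $j=0$ is the last assertion of the lemma.

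Finally, $\Pi u_j$ vanishes for $t\ge4T_0$, and before that time the weight is $\ls L^j$ on the support of $u_j$. So $\int\|V^2[\Pi u_j]\|_t\ls h/m$, and \eqref{pump} gives $\int\|Q(\Pi u_j,\om^p)\|_t\ls L^2h$. Since $\|\om^c_{in}\|_0\ls h$, Lemma \ref{lin}(a) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{early}]
Let $u^a=bS(t)g^\sharp$. Then $\Pi u^a=0$ on $[0,T_1]$, and $Z(u^a)\ls\cM$. Write
\[
\om=\om^p+u,\qquad u=u^c+u^a+e .
\]
The error satisfies $e=\cT e+\cG F$, with
\[
F=Q(\om,u)+Q((1-\Pi)\om,\om^p)=-\na\cdot\mathbf F,\qquad \mathbf F=Vu+V[(1-\Pi)\om]\,\om^p .
\]
Assume that $\Theta\le1$ and $Z(e)\le\cM$ on $[0,t^*]$. Then $Z(u)\ls\cM$ and $Z(\om)\ls L\ve$. Moreover
\[
\int\|V^2\|_t\le\cK,\qquad \int\|V^1\|_t\le N^{-1/2},\qquad \int\|V^2[(1-\Pi)\om]\|_t\ls L\ve/\mu .
\]
Consequently
\begin{equation}\label{F2}
\int\|\mathbf F^2\|_t\ls\cK\cM+(L\ve)^2/\mu\ls L^3\vr^2h^2,\qquad \int\|\mathbf F^1\|_t\ls N^{-1/2}L\ve .
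\end{equation}
By Lemma \ref{lin}(b) and (c),
\begin{equation}\label{Ie}
\cI(e)\le2\cI(\cG F)\ls L^5\vr\,h/m .
\end{equation}

Next we estimate $F$ itself. We have $\|V^2\|_t\le\cK\dot\Theta$ and $\|V^1\|_t\le N^{-1/2}\dot\Theta$, while $\dot\Theta=m|\dot\sigma|\le2|\dot\lambda|/h$. Writing $\pa_y=(\pa_y+t\pa_x)-t\pa_x$, we get
\[
\int\|Q(\om,u)\|_t\ls\big(\cK/h+\cK mT_1+mN^{-1/2}\big)Z(u)\ls L^5\vr h .
\]
The other term satisfies
\[
\int\|Q((1-\Pi)\om,\om^p)\|_t\ls(L\ve)^2mT_1/\mu+N^{-1/2}mL\ve\ls L^6\vr^2h .
\]
Lemma \ref{lin}(a), \eqref{pump} and \eqref{Ie} now give
\[
Z(e)\ls L^5\vr h+L\ve mT_1\,\cI(e)\ls L^9h\ls L^{-11}\cM .
\]

It remains to improve the bound on $\Theta$. By Lemma \ref{chain} and \eqref{Ie},
\[
\int\|V^2\|_t\ls L\ve/\mu+L^2h/m+\cI(e)\ls\cK/L .
\]
Also $\int\|V^1_{\neq}\|_t\ls\Lambda L\ve\ll N^{-1/2}$. By \eqref{zero},
\[
\|V_0^1\|_t\le\int\|V^2\|_t\|\om\|_t\ls\cK L\ve=L^5h^2\ll N^{-7/4}.
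\]
Since $T_1\le N$, we get $\Theta\le\frac12$. So the bootstrap assumptions persist up to $T_1$, and the second condition in \eqref{near} holds.

The zero mode $e_0$ solves the heat equation with source $-\pa_y(\mathbf F^2+V^2[\Pi e]\om^p)_0$. Since $\lambda\ge h/2$, \eqref{F2} and \eqref{Ie} give
\[
\|\pa_ye_0\|_W\ls h^{-2}\big(L^3\vr^2h^2+L\ve\,\cI(e)\big)\ls L^7\vr\ll L^{-2}.
\]
With Lemma \ref{chain}, this is the first condition in \eqref{near}.

At the time $T_1$ we have $e^L\ge B_*^2$. So the modes $k\in m\Z\setminus\{0\}$ of $\om$ have $W$ norm $\ls L\ve B_*^{-2}\le N^2b^2$. On the modes $k\notin m\Z$ we have $\om=u^a+e$. There $e$ has $W$ norm at most $Z(e)/B_*\ls L^{-11}b$, and
\[
\|u^a(T_1)-bg^*\|_W\ls b(hT_1+\nu T_1h^{-2})\ll b/L .
\]
This is the third condition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(2)} and Corollary \ref{Lp}]
Take $b=\nu^{10+s}$. For $s\le\frac12$ let $\om_{in}=\om^*+bg^*$. It satisfies \eqref{near} at time $0$, and
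\[
\|V_{in}\|+\|\om_{in}\|_{H^s}\ls h^{3/2-s}\le\nu^{\beta_s}L^{3/2}.
\]
For $s>\frac12$ use the datum of Proposition \ref{early}, whose size is given by \eqref{size}. In both cases the size is at most $\nu^{\beta_s-\epsilon}$ if $\delta$ is small enough. Proposition \ref{late} gives the conclusion with $\gamma=\delta/12$.

For the corollary, H\"older's inequality gives $[f]\ls N^{1/q}\|f\|_{L^q}$, so Theorem \ref{strip} applies below the stated exponent. Above it, use $\|\om^*+bg^*\|_{L^2\cap L^q}\ls h^{1+1/q}$.
\end{proof}

\section{Appendix}
\subsection{A trilinear inequality}
\begin{lemma}\label{tri}
Let $D=|\xi_1|+|k_1|+|k_2|+|k_3|$. For $F,G,H\ge0$,
\[
\int_{p_3=p_1+p_2,\ k_2k_3\ne0}D^{-1}F(p_1)G(p_2)H(p_3)\ls\|F\|_{L^2}\|G\|_{L^2}\|H\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Apply Cauchy--Schwarz in $\xi_2$ and then in $\xi_1$. This leaves
\[
\sum_{k_3=k_1+k_2}(|k_1|+|k_2|+|k_3|)^{-1/2}F_{k_1}G_{k_2}H_{k_3},
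\]
where $F_k=\|F(k,\cdot)\|_{L^2}$, and likewise for $G$ and $H$. The part where $|k_1|$ is the smallest of the three is at most
\[
\Big(\sum F_{k_1}^2G_{k_2}^2\Big)^{1/2}\Big(\sum_{k_3\ne0}H_{k_3}^2\sum_{|k_1|\le|k_3|}|k_3|^{-1}\Big)^{1/2}\ls\|F\|_{L^2}\|G\|_{L^2}\|H\|_{L^2}.
\]
The other two parts are treated in the same way.
\end{proof}

\subsection{The Green function}
On functions of zero mean in $x$, $(-\Delta)^{-1}$ is convolution with
\begin{equation}\label{Gam}
\Gamma=\frac1{4\pi}\sum_{k\ne0}\frac{e^{ikx-|k||y|}}{|k|}=-\frac1{4\pi}\ln\big(1-2e^{-|y|}\cos x+e^{-2|y|}\big).
\end{equation}
For $y\neq0$, both $\mathsf K=\Gamma$ and $\mathsf K=\pa_x^{-1}\Gamma$ satisfy
\[
|\mathsf K|\ls(1+\ln_+|z|^{-1})e^{-|y|/2},\qquad |\na^j\mathsf K|\ls|z|^{-j}e^{-|y|/2}\quad(j\ge1).
\]
The kernel $\pa_x\Gamma$ is smooth away from the origin. The entries of $\na V$ are combinations of $\om$ and $\na\pa_x\Gamma*\om$. Splitting the kernel at $|z|=\rho\le1$ gives
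\begin{equation}\label{log}
\|\na V\|_\infty\ls\ln(e/\rho)\|\om\|_\infty+\rho\|\na\om\|_\infty .
\end{equation}

\subsection{The strip norm}
Split $f$ at $|\xi|=N$. The high frequencies contribute at most $N^{1/2-s}\|f\|_{H^s}$ to $[f]$. The low frequencies are bounded in $L^\infty_yL^2_x$ by
\[
C\Big(\int_{|\xi|\le N}(1+\xi^2)^{-s}d\xi\Big)^{1/2}\|f\|_{H^s}.
\]
Hence
\begin{equation}\label{emb}
[f]\le C\Lambda^{1/2}N^{(1/2-s)_+}\|f\|_{H^s}.
\end{equation}
Since $\nu^{\beta_s}=N^{-1-(1/2-s)_+}$, Theorem \ref{strip} implies Theorem \ref{main}(1), after increasing $A$ by one.

\end{document}
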